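\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\B{\mathbb B}
\def\Pc{\mathcal P}\def\Fc{\mathcal F}\def\Gc{\mathcal G}
\def\Ic{\mathcal I}\def\Kc{\mathcal K}\def\Nc{\mathcal N}
\def\1{\mathbf 1}\def\eps{\varepsilon}\def\om{\omega}
\def\hb{\bar h}\def\tr{\operatorname{tr}}\def\Var{\operatorname{Var}}

\begin{document}
\title{Optimal convergence rates for the approximation of stochastic
control problems under expectation constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
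We estimate the Hausdorff distance, in a Wasserstein metric, between the laws
attainable by a controlled diffusion and those attainable by a discrete time
scheme of step $h$. The volatility is controlled and may degenerate. For every
scheme that is consistent for the first two moments and has moments of order
$p>2$, the distance is $O(h^r)$ with $r=\min(1/2-1/p,1/4)$. For the Euler
scheme, and hence for piecewise constant controls, $r=1/2$. These bounds hold
for Markovian data, and for path-dependent data after replacing $h$ by
$h\log(1/h)$. Examples show that all the exponents are optimal. As a
consequence, the conditional rate of Pfeiffer, Tan and Zhou for problems under
expectation constraints becomes an unconditional one, with optimal exponent
$1/6$ under their moment condition, and the discrete Lagrange multipliers
converge.
\end{abstract}

\section{Introduction}

Consider a controlled diffusion
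\begin{equation}\label{sde}
X_t=x_0+\int_0^t\mu(s,X,\alpha_s)\,ds+\int_0^t\sigma(s,X,\alpha_s)\,dB_s ,
\end{equation}
whose coefficients may depend on the past of $X$, and the problem of minimizing
$\E[\Phi(X)]$ when finitely many expectations $\E[\Psi_i(X)]$ are prescribed or
bounded above. We ask how large an error is made when \eqref{sde} is replaced by
a controlled chain with time step $h$, in the manner of Kushner and Dupuis
\cite{KD}.

Pfeiffer, Tan and Zhou \cite{PTZ} proved a Lagrangian duality for this problem.
They also proved convergence of the values for all schemes whose increments have
the correct mean and variance and a third moment of order $h^{3/2}$. Their rate
\cite[Theorem 3.11]{PTZ} is conditional: a rate for the unconstrained problems
is taken as a hypothesis. When the volatility is controlled, they quote the
order $1/10$ for Markovian data, and the order $1/8$ of Dolinsky \cite{Dol} and
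Tan \cite{Tan} when the sets of admissible drifts and covariances do not depend
on the path.

The unconstrained Markovian problem has a long history. Krylov's method of
shaking the coefficients \cite{Kr00} bounds the error on one side by $h^{1/4}$
for the usual finite difference schemes. On the other side, for general monotone
schemes, Barles and Jakobsen \cite{BJ} obtained $h^{1/10}$ by means of switching
systems. The same two exponents appear in the recent work of Xu and Yue
\cite{XY} on bounded domains. Two-sided bounds of order $1/4$ are known for
schemes with a special structure \cite{Kr05,DJ}. Under a third moment condition,
Krylov \cite{Kr20} obtained the order $1/6$ in Peng's central limit theorem,
where the coefficients do not depend on the state. For piecewise constant
controls, the order $1/6$ of \cite{Kr99} was raised to $1/4$ by Jakobsen,
Picarelli and Reisinger \cite{JPR}, which is the limit of their method. The
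order $1/4$ is also obtained in \cite{LT} for the Euler discretization of
path-dependent mean field problems with uncontrolled volatility. We know of no
rate for general schemes with path-dependent, controlled and degenerate
volatility.

In this work we compare the two sets of attainable laws, instead of two value
functions. For Markovian data we obtain the following two-sided orders, each of
which is optimal.
\begin{center}
\begin{tabular}{lcc}
&earlier order&this paper\\\hline
schemes with three moments, as in \cite{PTZ}&$1/10$, as quoted in \cite{PTZ}&$1/6$\\
general schemes with four moments&$1/10$ \cite{BJ}&$1/4$\\
Euler scheme, piecewise constant controls&$1/4$ \cite{JPR}&$1/2$
\end{tabular}
\end{center}
For path-dependent data the exponents are the same, with a logarithmic factor.

In a first step we prove an abstract coupling result. A martingale can be
shadowed by any mechanism that reproduces its conditional covariances, however
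irregularly the higher moments of that mechanism depend on its own state. The
martingale is generated as a noisy observation of its shadow, and the resulting
filter is controlled by an entropy. This is inspired by the Kalman--Bucy filter
and by stochastic localization \cite{El13,EMZ}. The use of Fisher information
goes back to entropic proofs of the central limit theorem \cite{Bar}, and
Lemma \ref{tame} is an elementary relative of the decompositions in \cite{El20}.
The exponent $1/2-1/p$ is that of Sakhanenko \cite{Sak} for independent real
variables.

In a second step we treat the Euler scheme, for which the discrepancy between
the two processes can be kept exactly Gaussian. We combine the classical
completion of a martingale to a Gaussian variable (see e.g.\ \cite{Bol}) with a
rounding argument in the style of B\'ar\'any and Grinberg \cite{BG}. A Gaussian
discrepancy is also maintained, for another purpose, in \cite{LSS}. Finally, the
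duality of \cite{PTZ} transfers the estimates to the constrained problem.

Section \ref{s2} formulates the problems and Section \ref{s3} states the
results. Section \ref{s4} contains the examples showing optimality, and
Section \ref{s5} the proofs.

\section{Optimal control problems under expectation constraints}\label{s2}

We use the weak formulation of \cite{PTZ}. Let $\Omega=C([0,T],\R^n)$, with the
uniform norm $\|\cdot\|$, and let $A$ be a nonempty Polish space. The maps
$(\mu,\sigma):[0,T]\times\Omega\times A\to\R^n\times\R^{n\times n}$ are Borel
and non-anticipative. We write $|\cdot|$ for the Euclidean or Frobenius norm,
and $\B_\eps=[-\eps,\eps]^{m+\ell}$.

\subsection{The problem in continuous time}

A \emph{weak control} consists of a filtered probability space, a Brownian
motion $B$, a predictable $A$-valued process $\alpha$, and a continuous adapted
solution $X$ of \eqref{sde}. Let $\Pc$ be the set of the laws of $X$. Given
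$\Phi:\Omega\to\R$, $\Psi:\Omega\to\R^{m+\ell}$ and $z\in\R^{m+\ell}$, set
\[
V(z)=\inf\big\{\E^\P[\Phi]:\ \P\in\Pc,\
\E^\P[\Psi]-z\in\{0\}^m\times\R_-^\ell\big\}.
\]
The level $z$ is \emph{feasible} if some $\P\in\Pc$ satisfies this constraint.
The dual problem is
\[
D(z)=\sup_{\lambda\in\R^m\times\R^\ell_+}\big(d(\lambda)-\lambda\cdot z\big),
\qquad d(\lambda)=\inf_{\P\in\Pc}\E^\P[\Phi+\lambda\cdot\Psi],
\]
and $\Lambda(z)$ denotes its set of maximizers.

\subsection{The problem in discrete time}

Let $h=T/N\le1$ and $t_k=kh$, and let $H_h(t_k,\om,a,u)\in\R^n$ be a Borel
non-anticipative kernel. A \emph{discrete control} consists of a filtration
$(\Fc_k)$ and adapted sequences $a_k\in A$ and $U_k\in[0,1]$, with $U_{k+1}$
uniform and independent of $\Fc_k$. Its state is the linear interpolation $X^h$
of
\[
X^h_0=x_0,\qquad X^h_{t_{k+1}}=X^h_{t_k}+H_h(t_k,X^h,a_k,U_{k+1}).
\]
Let $\Pc_h$ be the set of the laws of $X^h$, and define $V_h,D_h,d_h,\Lambda_h$
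by substituting $\Pc_h$ for $\Pc$. Both $\Pc$ and $\Pc_h$ are convex, since one
may toss a coin at time $0$. The \emph{Euler kernel} is
\[
H_h(t_k,\om,a,u)=h\,\mu(t_k,\om,a)+\sqrt h\,\sigma(t_k,\om,a)\,\Gamma(u),
\]
where $\Gamma$ maps the uniform law to $\Nc(0,I)$.

\section{Main results}\label{s3}

\subsection{Assumptions}

\begin{assumption}\label{A1}
One has $|(\mu,\sigma)|\le K$ and
\[
|(\mu,\sigma)(t,\om,a)-(\mu,\sigma)(s,\om',a)|\le
K|t-s|^{1/2}+K\begin{cases}
\|\om_{t\wedge\cdot}-\om'_{s\wedge\cdot}\|&\text{in case (P)},\\
|\om_t-\om'_s|&\text{in case (M)}.\end{cases}
\]
\end{assumption}

The path-dependent case (P) and the Markovian case (M) are treated together,
with the following notation for a process or a sequence $Z$:
\[
\begin{array}{lll}
\text{(P)}:&\|Z\|_*^2=\E\big[\sup_t|Z_t|^2\big],&\hb=h\log(eN);\\[1mm]
\text{(M)}:&\|Z\|_*^2=\sup_t\E|Z_t|^2,&\hb=h.
\end{array}
\]
Let $\mathcal W(\P,\P')$ be the infimum of $\|X-X'\|_*$ over all couplings of
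$\P$ and $\P'$. In case (P) this is the usual $2$-Wasserstein distance on
$\Omega$. Let $\Delta_h$ be the Hausdorff distance between $\Pc$ and $\Pc_h$
for $\mathcal W$.

\begin{assumption}\label{A2}
For some $p\in(2,\infty]$ and all $(h,t_k,\om,a)$, the variable
$H=H_h(t_k,\om,a,U)$, with $U$ uniform, satisfies
\[
|\E H-h\mu(t_k,\om,a)|+|\Var H-h\sigma\sigma^\top(t_k,\om,a)|\le Kh^{3/2},
\qquad\|H\|_{L^p}\le K\sqrt h .
\]
\end{assumption}

\begin{assumption}\label{A3}
{\rm(i)} For $f=\Phi$ and $f=\Psi_i$, the difference $|f(\om)-f(\om')|$ is at
most $K(1+\|\om\|+\|\om'\|)$ times $\|\om-\om'\|$ in case {\rm(P)}, and times
$|\om_T-\om'_T|+\int_0^T|\om_t-\om'_t|dt$ in case {\rm(M)}.

\noindent{\rm(ii)} For some $\eps_0>0$, every $z\in\B_{\eps_0}$ is feasible for
the continuous time problem.
\end{assumption}

The schemes of \cite[Assumption 3.3]{PTZ} are those with $p=3$ and exact first
two moments. Condition (ii) above is the continuous time half of the
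qualification condition of \cite{PTZ}. We need no qualification of the discrete
problem, no compactness of $A$ and no continuity in $a$. A bounded running cost,
as regular as $\mu$, is included by adding a coordinate to the state.

\subsection{Approximation of the constrained control problems}

\begin{theorem}\label{T1}
Let Assumption \ref{A1} hold.

\noindent{\rm(i)} Under Assumption \ref{A2},
\[
\Delta_h\le C\,\hb^{\,r},\qquad r=\min\Big(\frac12-\frac1p,\ \frac14\Big).
\]
{\rm(ii)} For the Euler kernel, the same bound holds with $r=1/2$.

\noindent The constant $C$ depends only on $n$, $T$, $K$ and $p$.
\end{theorem}

\begin{theorem}\label{T2}
In either setting of Theorem \ref{T1}, let Assumption \ref{A3} hold.

\noindent{\rm(i)} There are $h_0,C>0$ such that, for $h\le h_0$ and
$z\in\B_{\eps_0/2}$, the sets $\Lambda(z)$ and $\Lambda_h(z)$ are nonempty,
$V(z)=D(z)$, $V_h(z)=D_h(z)$, and
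\[
|V_h(z)-V(z)|\le C\,\hb^{\,r}.
\]
{\rm(ii)} Let $z$ be interior to $\B_{\eps_0/2}$ and $\lambda_h\in\Lambda_h(z)$.
Then $\operatorname{dist}(\lambda_h,\Lambda(z))\to0$ as $h\to0$. For almost
every such $z$, $\Lambda(z)$ is a single point $\lambda^*$, and
$|\lambda_h-\lambda^*|\le C_z\hb^{\,r/2}$.
\end{theorem}

The convergence of the multipliers was left open in \cite[Section 4.2]{PTZ}.

\begin{corollary}\label{Cor}
Under Assumption \ref{A1}, every $\P\in\Pc$ is within $\mathcal W$-distance
$C\hb^{1/2}$ of a law in $\Pc$ whose control is constant on each
$(t_k,t_{k+1}]$. If there are no constraints and Assumption \ref{A3}{\rm(i)}
holds, the infimum of $\E[\Phi(X)]$ over such controls adapted to the Brownian
filtration exceeds $V$ by at most $C\hb^{1/2}$.
\end{corollary}

\subsection{Further discussions}

\paragraph{Finite differences.}
An explicit monotone finite difference scheme with bounded stencil, first order
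consistency and $\Delta x\asymp\sqrt h$ satisfies Assumption \ref{A2} with
$p=\infty$. In case (M) its error is therefore $O(\Delta x^{1/2})$ on both
sides, whereas \cite{BJ} gives $O(\Delta x^{1/5})$ on one side. The tolerance
$Kh^{3/2}$ is needed to include upwinding. For instance, the kernel of
\cite[Section 4.1]{PTZ} has variance $\sigma^2h+\mu h\Delta x-\mu^2h^2$.

\paragraph{What remains open.}
The examples below show that the bounds on $\Delta_h$ and on the values are
optimal in case (M), for every $p$ and for the Euler kernel. In case (P), the
bound on $\Delta_h$ is optimal for the Euler kernel, logarithm included. For
general kernels in case (P) the exponent is optimal, but we do not know whether
the factor $(\log eN)^r$ can be removed. Nor do we know the best exponent for
$p>4$ within the subclass of kernels whose variance is exact.

\section{Examples}\label{s4}

In all the examples $x_0=0$, there are no constraints, and the coefficients are
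Markovian and independent of $h$.

\begin{example}[The exponent $1/2-1/p$ for $2<p\le4$]
Take $T=n=2$, $A=[0,1]$, $\chi(x)=|x|\wedge1$, and
\[
dX^1_t=2\alpha_t(1-t)^+dt,\qquad dX^2_t=\chi(X^1_t)(t-1)^+dB^2_t,\qquad
\Phi=|X_T^2|-\sqrt{\tfrac2{3\pi}}\,\chi(X^1_T).
\]
Given the past at time $1$, $X^2_T$ has law $\Nc(0,\chi(X^1_T)^2/3)$. Hence
$\E\Phi=0$ for every control, and $V=0$.

Let $\eps=h^{1/2-1/p}$ and $v=(\chi(\om^1_{t_k})(t_k-1)^+)^2$. The first
coordinate of $H_h$ is $2a(1-t_k)^+h$. If $v>\eps^2$, the second is
$\pm\sqrt{vh}$ with equal probabilities. Otherwise it is $\pm\eps$ with
probability $vh/(2\eps^2)$ each, and $0$ with the remaining probability; its
$p$-th absolute moment is then at most $h\eps^p=h^{p/2}$. So Assumption \ref{A2}
holds with exact first two moments.

Since $h\sum_k2(1-t_k)^+\ge1$, some constant control makes the first coordinate
equal to $\eps$ at all $t_k\ge1$. The second then has absolute mean at most
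$\eps h\sum_{k<N}((t_k-1)^+)^2\le\eps/3$. Therefore
\[
V-V_h\ge\Big(\sqrt{\tfrac2{3\pi}}-\tfrac13\Big)\eps\ge\tfrac18h^{1/2-1/p}.
\]
For $p=3$, this shows that $1/6$ is optimal in the setting of \cite{PTZ}.
\end{example}

\begin{example}[The exponent $1/4$ for $p\ge4$]
This is the familiar numerical diffusion of the upwind scheme. Take $T=n=1$,
$\mu=1$, $\sigma=0$ and $\Phi=|X_1-1|$, so that $V=0$. Let $H_h=\sqrt h$ with
probability $\sqrt h$, and $H_h=0$ otherwise. Assumption \ref{A2} holds with
$p=\infty$, and the central limit theorem gives $V_h\sim\sqrt{2/\pi}\,h^{1/4}$.
\end{example}

\begin{example}[The exponent $1/2$]
Take $T=1$, $A=[-1,1]$, a scalar Brownian motion $W$, and $dX^1=dW$,
$dX^2=\alpha\,dW$, $\Phi=|X^2_1-\sin X^1_1|$. One has
$\sin W_1=\int_0^1\theta_t\,dW_t$ with $\theta_t=e^{(t-1)/2}\cos W_t$, so $V=0$.

For a piecewise constant control, the Euler scheme is exact at the grid times,
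and the martingale $M=\int(\alpha-\theta)dW$ satisfies
\[
\langle M\rangle_1\ge R:=\frac1{2h}\sum_k
\iint_{[t_k,t_{k+1}]^2}(\theta_t-\theta_s)^2\,ds\,dt .
\]
The process $\theta$ is a martingale with volatility $-e^{(t-1)/2}\sin W_t$.
Hence $\E R\ge ch$ and $\E R^2\le Ch^2$, and the Paley--Zygmund inequality gives
$\P(R\ge c'h)\ge c'$. By Burkholder's weak type inequality
$x\,\P(\langle M\rangle_1\ge x^2)\le C\,\E|M_1|$, we get $V_h\ge c''\sqrt h$.
So Theorem \ref{T1}(ii) and Corollary \ref{Cor} are optimal in case (M).

For case (P), take $X=B$. The functional
$\max_k|\om_{t_k+h/2}-\frac12(\om_{t_k}+\om_{t_{k+1}})|$ is $2$-Lipschitz,
vanishes on piecewise linear paths, and has mean at least $c\hb^{1/2}$ under
Wiener measure. Thus $\Delta_h\ge c\hb^{1/2}/2$.
\end{example}

\section{Proofs}\label{s5}

Throughout, $G$ denotes an $\Nc(0,I)$ vector independent of the other variables
under discussion, and $\zeta_{\le k}=(\zeta_j)_{j\le k}$.

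\subsection{An abstract coupling result}

Fix $p\in(2,4]$ and $\kappa>0$. In this subsection, the constants depend only
on $n$.

A \emph{leader} is a process $(\zeta_k)_{0\le k\le N}$ in a Polish space, with
an $\R^n$-valued component $\xi_k$. Given $\zeta_{\le k}$, the vector
$\xi_{k+1}$ is required to be centered, with $p$-th absolute moment at most
$\kappa$. Its conditional covariance is denoted by $S_k(\zeta_{\le k})$.

A \emph{follower} is a family of Borel probability kernels
$\Kc_k(\zeta_{\le k},w_1,\dots,w_k;dw)$ on a Polish space, where $w$ has an
$\R^n$-valued component $\eta$. Under $\Kc_k$, the vector $\eta$ is required to
be centered, with covariance $S_k(\zeta_{\le k})$ and $p$-th absolute moment at
most $\kappa$.

\begin{proposition}\label{P}
Let $\eps\ge\kappa^{1/p}$. On some probability space there are a copy of $\zeta$
and variables $w_1,\dots,w_N$ such that $w_{k+1}$ has law
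$\Kc_k(\zeta_{\le k},w_{\le k};\cdot)$ given
$\Fc_k=\sigma(\zeta_{\le k},w_{\le k})$, and
\[
\sum_{j\le k}(\eta_j-\xi_j)=M_k+\eps D_k,\qquad
\E\max_k|M_k|^2\le C(\eps^2+N\kappa\eps^{2-p}),\qquad\E e^{c|D_k|^2}\le C .
\]
\end{proposition}

Note that $\xi$ is a martingale difference sequence only in the filtration of
the leader, and not in $(\Fc_k)$.

The proof rests on the following functional of the law of a square integrable
vector $Y$:
\[
F(Y)=\mathrm{KL}\big(\mathrm{Law}(Y-\E Y+G)\,\big\|\,\Nc(0,3I)\big)\ge0 .
\]
Up to a constant, $F(Y)$ is $\frac16\E|Y-\E Y|^2$ minus the differential entropy
of $Y+G$; in particular it is finite. Write $F(Y|J)$ for its value at the
conditional law of $Y$ given $J$, and $\mathsf I$ for mutual information. For
centered $Y$, it follows that
\begin{equation}\label{cond}
\E F(Y|J)=F(Y)+\mathsf I(Y+G;J)-\tfrac16\E\big|\E[Y|J]\big|^2 .
\end{equation}
The first lemma shows that heavy tails can be removed by conditioning, while
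decreasing $F$.

\begin{lemma}\label{tame}
For every centered square integrable $Y$ there is a function $J$ of $Y$ such that
\[
\E F(Y|J)+\tfrac1{12}\E\big|\E[Y|J]\big|^2\le F(Y),\qquad
\E\exp\big(c|Y-\E[Y|J]|^2\big)\le C .
\]
\end{lemma}

\begin{proof}
For $j\in\mathbb Z^n$, let $p_j$ be the probability that $Y$ lies in the cube
$j+[-\frac12,\frac12)^n$. Call this cube heavy if $|j|\ge10\sqrt n$ and
$p_j\ge e^{-|j|^2/100}$. Set $J=j$ if $Y$ lies in the heavy cube $j$, and $J=0$
if $Y$ lies in no heavy cube.

For heavy $j$ we have $|\E[Y|J=j]|\ge|j|/2$. Applying $-x\log x\le1-x$ to
$x=\P(J=0)$, we bound the Shannon entropy of $J$ by
\[
\sum_{j\text{ heavy}}p_j\Big(\frac{|j|^2}{100}+1\Big)
\le\frac1{50}\sum_{j\text{ heavy}}p_j|j|^2\le\frac1{12}\E\big|\E[Y|J]\big|^2 .
\]
This entropy dominates $\mathsf I(Y+G;J)$, so \eqref{cond} gives the first claim.

Next, $|Y-J|\le C$ on the heavy cubes and on those with $|j|<10\sqrt n$. On the
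other cubes, $|Y-J|\le2|j|$ and $p_j<e^{-|j|^2/100}$. Hence
$\E e^{|Y-J|^2/800}\le C$. Since $Y-\E[Y|J]=(Y-J)-\E[Y-J|J]$, the second claim
follows from the inequalities of Jensen and Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{step}
Let $Y$ be centered with $L:=1+\E|Y|^4<\infty$, let $S$ be a deterministic
matrix, and let $\delta\le1$. Suppose that
\[
\E[\eta|Y]=0,\qquad\E[\eta\eta^\top|Y]=S,\qquad\E[|\eta|^4|Y]\le\delta,
\]
and put $Y'=Y+\eta$. Let $\xi$ be centered, with covariance $S$ and
$\E|\xi|^4\le\delta$. Denote by $\E_0$ the expectation under which $\xi$ and
$Y'$ are independent, and set
\[
\tau=\tfrac12\xi\cdot Y',\qquad\psi=\Pi\big(\tau\1_{|\tau|\le1/8}\big),\qquad
\Pi f=f-\E_0[f|\xi]-\E_0[f|Y']+\E_0f .
\]
Then the density $1+\psi$ defines a coupling of the laws of $\xi$ and $Y'$,
under which
\begin{equation}\label{onestep}
\E F(Y'|\xi)+\tfrac16\E\big|\E[Y'|\xi]-\xi\big|^2\le F(Y)+CL\delta .
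\end{equation}
\end{lemma}

\begin{proof}
We have $|\psi|\le1/2$ and $\E_0[\psi|\xi]=\E_0[\psi|Y']=0$, so the marginals are
preserved. Let $Z=Y'+G$, with density $q$, and let $\varphi$ be the density of
$\Nc(0,3I)$. Put $g=\log(q/\varphi)$, $\rho=\nabla g$, and
\[
s=\tr S\le\sqrt\delta,\qquad\Ic=\E[\rho(Z)^\top S\rho(Z)],\qquad
b=\E[\rho(Z)^\top SZ].
\]
By Jensen's inequality,
\[
0\le\log\frac{(2\pi)^{-n/2}}{q(z)}\le\frac12\big(|z|^2+\E|Y'|^2\big),
\qquad\text{so}\quad|g(z)|\le C(\sqrt L+|z|^2).
\]
Moreover $\nabla\log q(z)=-\E[G|Z=z]$, and
$\E[e^{|G|^2/2}|Z=z]=(2\pi)^{-n/2}/q(z)$. The latter identity yields
$\E[|G|^2|Z=z]\le|z|^2+\E|Y'|^2$. Thus $\rho$ grows at most linearly and
$\nabla\rho=\Var(G|Z=\cdot)-\frac23I$ at most quadratically, which justifies the
integrations by parts below. We also record
\begin{equation}\label{ids}
\E[Y'|Z]=\tfrac23Z+\rho(Z),\qquad\E[Z^\top SZ]=3b+3s,\qquad
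\E[Y'^\top SY']=3b+2s .
\end{equation}
The last two follow from $\E[\nabla\log q(Z)Z^\top]=-I$.

\medskip\noindent\emph{Step 1: adding $\eta$.} We claim that
\begin{equation}\label{sig}
F(Y')-F(Y)\le-\tfrac12\Ic+\tfrac16b+C\sqrt{L\delta\,\Ic}+CL\delta .
\end{equation}
Let $u(y)=\E g(y+G)$. Then $F(Y')=\E u(Y')$, whereas $F(Y)-\E u(Y)$ is the
relative entropy of the law of $Y+G$ with respect to $q$. Hence
$F(Y')-F(Y)\le\E[u(Y')-u(Y)]$.

Differentiating the Gaussian kernel gives $|D^ju(y)|\le C(\sqrt L+|y|^2)$ for
$0\le j\le4$. Put $W=\sqrt L+|Y|^2$, so that $W\ge1$ and $\E W^2\le4L$. We use
Taylor's formula when $|\eta|\le1$, and bound each term separately when
$|\eta|>1$, to get
\begin{align*}
\Big|u(Y')-\sum_{j\le3}\tfrac1{j!}D^ju(Y)[\eta,\dots,\eta]\Big|&\le CW|\eta|^4,\\
|D^2u(Y')-D^2u(Y)-D^3u(Y)[\eta]|&\le CW|\eta|^2,\\
|D^3u(Y')-D^3u(Y)|&\le CW(|\eta|+|\eta|^2).
\end{align*}
The first two bounds give
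\[
\E[u(Y')-u(Y)]\le\tfrac12\E\tr(SD^2u(Y'))
+\tfrac16\E D^3u(Y)[\eta,\eta,\eta]+CL\delta .
\]
An integration by parts shows that
\[
\E\tr(SD^2u(Y'))=\E\tr(S\nabla\rho(Z))
=-\E\big[\rho(Z)^\top S(\rho(Z)-Z/3)\big]=-\Ic+b/3 .
\]
For a $3$-tensor $\Theta$, write
$|\Theta|_S^2=\sum_{i,i',j,k}S_{ii'}\Theta_{ijk}\Theta_{i'jk}$. By
Cauchy--Schwarz,
\[
\big|\E D^3u(Y)[\eta,\eta,\eta]\big|\le\sqrt\delta\,
\big(\E|D^3u(Y)|_S^2\big)^{1/2}.
\]
The third Taylor bound gives
$\E|D^3u(Y')-D^3u(Y)|_S^2\le CLs(s+\delta)\le CL\delta$. Finally,
\[
\partial_{ijk}u(y)=\E\big[\rho_i(y+G)(G_jG_k-\1_{j=k})\big],
\]
so that $\E|D^3u(Y')|_S^2\le C\Ic$. This proves \eqref{sig}.

\medskip\noindent\emph{Step 2: observing $\xi$.} By \eqref{cond}, the left side
of \eqref{onestep} equals
\begin{equation}\label{lhs}
F(Y')+\mathsf I(Z;\xi)+\tfrac16s-\tfrac13\E[\xi\cdot Y'].
\end{equation}
Let $\vartheta=\E_0\tau^4\le CL\delta$. Since $\Pi\tau=\tau$, the difference
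$e=\tau-\psi$ equals $\Pi(\tau\1_{|\tau|>1/8})$. Therefore
$\E_0|e|^\gamma\le C\vartheta$ for all $\gamma\in[1,4]$, and H\"older's
inequality gives
\begin{equation}\label{hold}
\E_0\big[|\tau|^i|e|^j\big]\le C\vartheta\qquad
(i\ge0,\ j\ge1,\ i+j\le4,\ \text{integers}).
\end{equation}
Consequently, by \eqref{ids},
\begin{equation}\label{cov}
\E[\xi\cdot Y']=2\E_0[\tau\psi]=2\E_0\tau^2+O(L\delta)
=\tfrac32b+s+O(L\delta).
\end{equation}

Denote $\E_0[\,\cdot\,|\xi,Z]$ by a bar. The density of $(\xi,Z)$ with respect
to the product of its marginals is $1+\bar\psi$, and
$\bar\tau=\frac12\xi\cdot(\frac23Z+\rho(Z))$. Conditional expectation contracts
every $L^\gamma$, so \eqref{hold} also holds for $\bar\tau$ and $\bar e$. For
$|x|\le1/2$ one has $(1+x)\log(1+x)\le x+x^2/2-x^3/6+x^4$. Hence
\[
\mathsf I(Z;\xi)\le\tfrac12\E_0\bar\tau^2-\tfrac16\E_0\bar\tau^3+CL\delta .
\]
By \eqref{ids}, $\frac12\E_0\bar\tau^2=\frac13b+\frac16s+\frac18\Ic$.

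For the cubic term, fix $x\in\R^n$. As $Z$ is centered, an integration by parts
gives $\E(x\cdot Z)^3=3\E[(x\cdot Z)^2\,x\cdot\rho(Z)]$. Thus every term in the
expansion of $\E(x\cdot(\frac23Z+\rho(Z)))^3$ contains a factor $x\cdot\rho(Z)$.
Since $\|Z\|_{L^4}+\|\rho(Z)\|_{L^4}\le CL^{1/4}$, the whole expression is at
most $C\sqrt L\,|x|^2\|x\cdot\rho(Z)\|_{L^2}$ in absolute value. Integrating
with respect to the law of $\xi$ gives
$|\E_0\bar\tau^3|\le C\sqrt{L\delta\,\Ic}$. We have shown that
\begin{equation}\label{obs}
\mathsf I(Z;\xi)\le\tfrac13b+\tfrac16s+\tfrac18\Ic
+C\sqrt{L\delta\,\Ic}+CL\delta .
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.} Insert \eqref{sig}, \eqref{cov} and
\eqref{obs} into \eqref{lhs}. The coefficient of $b$ is
$\frac16+\frac13-\frac12=0$, and that of $s$ is $\frac16+\frac16-\frac13=0$.
What remains is
\[
F(Y)-\tfrac38\Ic+C\sqrt{L\delta\,\Ic}+CL\delta\le F(Y)+C'L\delta .\qedhere
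\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
\emph{Step 1: the case $p=4$, $\eps=1$, $\kappa=\delta\le1$.}
Let $Y_k=\sum_{j\le k}\eta_j$. We construct the variables by induction, together
with $\sigma$-fields $\sigma(\zeta_{\le k})\subset\Gc_k\subset\Fc_k$. Write
$\bar Y_k=\E[Y_k|\Gc_k]$. Start from $\zeta_0$ with its prescribed law and
$\Gc_0=\sigma(\zeta_0)$. Step $k+1$ has three parts.

(a) Draw $w_{k+1}$ from $\Kc_k$. Conditionally on $\Gc_k$, the pair
$(Y_k-\bar Y_k,\eta_{k+1})$ satisfies the hypotheses of Lemma \ref{step} with
$S=S_k$.

(b) Let $\mathsf P_k$ be the prescribed conditional law of $\zeta_{k+1}$ given
$\zeta_{\le k}$. Let $\psi_k$ be the function of Lemma \ref{step} for the
conditional law of $Y_{k+1}-\bar Y_k$ given $\Gc_k$ and the law of $\xi$ under
$\mathsf P_k$. Given everything constructed so far, draw $\zeta_{k+1}$ from
\[
\big(1+\psi_k(\xi,Y_{k+1}-\bar Y_k)\big)\,\mathsf P_k(d\zeta).
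\]
Given $\Gc_k$ alone, $\zeta_{k+1}$ has law $\mathsf P_k$, so the leader has the
right law. Put $\Gc'_k=\Gc_k\vee\sigma(\zeta_{k+1})$. The conditional law of
$Y_{k+1}$ given $\Gc_k'$ depends on $\zeta_{k+1}$ only through $\xi_{k+1}$.

(c) Apply Lemma \ref{tame} to the conditional law of
$Y_{k+1}-\E[Y_{k+1}|\Gc'_k]$ given $\Gc_k'$. This yields a variable $J$, and we
put $\Gc_{k+1}=\Gc'_k\vee\sigma(J)$.

The constructions in both lemmas are explicit, hence measurable in the
conditional laws. Now set
\[
D_k=Y_k-\bar Y_k,\qquad M_k=\bar Y_k-\sum_{j\le k}\xi_j .
\]
By Lemma \ref{tame}, $\E e^{c|D_k|^2}\le C$, and in particular $\E|D_k|^4\le C$.
The process $M$ is a $(\Gc_k)$-martingale. Its increment is the sum of the
orthogonal terms
\[
\E[Y_{k+1}|\Gc'_k]-\bar Y_k-\xi_{k+1}\qquad\text{and}\qquad
\bar Y_{k+1}-\E[Y_{k+1}|\Gc'_k].
\]
Lemma \ref{step} controls the first and Lemma \ref{tame} the second:
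\[
\E F(Y_{k+1}|\Gc_{k+1})+\tfrac1{12}\E|M_{k+1}-M_k|^2
\le\E F(Y_k|\Gc_k)+C\delta .
\]
Since $F\ge0$ and $F(0)\le C$, summation and Doob's inequality give
$\E\max_k|M_k|^2\le C(1+N\delta)$.

\medskip\noindent\emph{Step 2: the general case.}
After dividing by $\eps$, we may assume that $\eps=1$ and that the $p$-th
moments are at most $\delta=\kappa\eps^{-p}\le1$. For a centered $\xi$ with
covariance $S$ and $\E|\xi|^p\le\delta$, put $\xi'=\xi\1_{|\xi|\le1}$ and
\[
R=S-\Var\xi'=\E[\xi\xi^\top\1_{|\xi|>1}]+(\E\xi')(\E\xi')^\top,\qquad
\xi^\circ=\xi'-\E\xi'+R^{1/2}G .
\]
Then $R\ge0$ and $\tr R\le2\delta$. The vector $\xi^\circ$ is centered with
covariance $S$, and
\[
\E|\xi-\xi^\circ|^2\le3\delta,\qquad\E|\xi^\circ/4|^4\le\delta .
\]
Perform this operation conditionally on the past, for the leader and for the
follower, and append $\xi^\circ$ to $\zeta$ and $\eta^\circ$ to $w$. Apply
Step 1 to $\xi^\circ/4$ and $\eta^\circ/4$. The sums of $\xi_j-\xi_j^\circ$ and
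of $\eta_j-\eta^\circ_j$ are martingales, in the filtration of the leader and in
$(\Fc_k)$ respectively. Each has second moment at most $3N\delta$, so by Doob's
inequality they can be included in $M$.
\end{proof}

We shall use the proposition with $\kappa=Ch^{p/2}$ and $\eps^p=N\kappa h/\hb$,
which is allowed because $\hb/h\le N$. The exponential bound gives
$\|D\|_*^2\le C\hb/h$ in both cases (P) and (M). Therefore
\begin{equation}\label{shadow}
\Big\|\Big(\sum_{j\le k}(\eta_j-\xi_j)\Big)_k\Big\|_*
\le C\eps\,(\hb/h)^{1/2}\le C\,\hb^{\,1/2-1/p}.
\end{equation}

\subsection{Two stability lemmas}

The kernel $H_h$ has no regularity in $\om$. The next lemma replaces the
synchronous coupling that such regularity would provide.

\begin{lemma}\label{covch}
Let $a,b$ be symmetric nonnegative matrices, and let $H$ be centered with
covariance $a^2$. There are matrices $T_1,T_2$, Borel functions of $(a,b)$, such
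that $\eta=T_1H+T_2G$ has covariance $b^2$ and
\[
\E|\eta-H|^2\le C|a-b|^2,\qquad\|\eta\|_{L^p}\le C(\|H\|_{L^p}+|b|).
\]
\end{lemma}

\begin{proof}
Let $\theta=|a-b|$. If $\theta=0$, take $\eta=H$. Otherwise put
\[
Q=a^2(a^2+\theta^2I)^{-1},\qquad T_1=ba(a^2+\theta^2I)^{-1},\qquad
T_2=b(I-Q^2)^{1/2}.
\]
Then $T_1a=bQ$, so $\eta$ has covariance $b^2$. Writing $b=a+(b-a)$ shows that
the operator norm of $T_1$ is at most $3/2$. Finally
$\E|\eta-H|^2=|bQ-a|^2+|T_2|^2$. Replacing $b$ by $a$ changes each of these two
norms by at most $\theta$, and the operator norms of $a(I-Q)$ and
$a(I-Q^2)^{1/2}$ are at most $\theta/2$ and $\sqrt2\,\theta$.
\end{proof}

We combine it with the inequalities of Powers--St{\o}rmer \cite{PS} and
Araki--Yamagami \cite{AY}: for $S,S'\ge0$ and square matrices $\sigma,\sigma'$,
\begin{equation}\label{mat}
|S^{1/2}-S'^{1/2}|^2\le C|S-S'|,\qquad
|(\sigma\sigma^\top)^{1/2}-(\sigma'\sigma'^\top)^{1/2}|
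\le\sqrt2\,|\sigma-\sigma'| .
\end{equation}

The coefficients are bounded. Hence the exponential martingale inequality and a
union bound show that, for any weak control,
\begin{equation}\label{Xi}
\E\,\Xi\le C\log(eN),\qquad\text{where}\quad
\Xi=\max_{j<k}\ \sup_{s,t\in[t_j,t_k]}\frac{|X_t-X_s|^2}{t_k-t_j}.
\end{equation}
For $X$ and $X^h$ defined on the same space, put
$e_k=\|(X^h-X)_{t_k\wedge\cdot}\|_*$.

\begin{lemma}\label{gron}
Suppose that $X^h_{t_k}-X_{t_k}=R_k+\sum_{j\le k}(u_j+v_j)$, where $(v_j)$ is a
martingale difference sequence, $\|R\|_*\le C\beta$, and
\[
h^{-2}\E|u_j|^2+h^{-1}\E|v_j|^2\le C(e_{j-1}^2+\beta_j^2),\qquad
h\sum_j\beta_j^2\le C\beta^2 .
\]
Then $\|X^h-X\|_*\le C(\beta+\hb^{1/2})$.
\end{lemma}

\begin{proof}
The process $X$ is within $C\hb^{1/2}$ of its linear interpolation for
$\|\cdot\|_*$; in case (P) this follows from \eqref{Xi}. By the inequalities of
Doob and Cauchy--Schwarz, $e_k^2\le C(\beta^2+\hb)+Ch\sum_{j<k}e_j^2$.
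Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}(i)}

We may assume that $p\le4$, so that $r=1/2-1/p$ and $h^{1/4}\le\hb^{\,r}$.

\paragraph{Step 1: from a weak control to a discrete control.}
Fix a weak control, and write $(\mu_k,\sigma_k)(a)=(\mu,\sigma)(t_k,X,a)$. Put
\[
\xi_{k+1}=\int_{t_k}^{t_{k+1}}\sigma_k(\alpha_s)\,dB_s,\qquad
\nu_{k+1}=\frac1h\int_{t_k}^{t_{k+1}}\delta_{\alpha_s}\,ds .
\]
The leader is $\zeta_k=(X_{t_k\wedge\cdot},\xi_k,\nu_k)$, with $\zeta_0$
deterministic. Let $\pi_k=\E[\nu_{k+1}|\zeta_{\le k}]$, a random probability
measure on $A$. Then
\[
S_k=h\int\sigma_k\sigma_k^\top(a)\,\pi_k(da),
\]
and the conditional $p$-th moments are at most $Ch^{p/2}$. Freezing the
coefficients costs $O(h)$ in mean square. Also, the terms
$h\int\mu_j\,d(\nu_{j+1}-\pi_j)$ are martingale differences of size $O(h)$.
Hence
\begin{equation}\label{lead}
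\E\max_k\Big|X_{t_k}-x_0-\sum_{j<k}
\Big(h\!\int\!\mu_j\,d\pi_j+\xi_{j+1}\Big)\Big|^2\le Ch .
\end{equation}
This estimate depends only on the law of $\zeta$.

The follower is $w_{k+1}=(a_k,U_{k+1},\eta_{k+1})$, defined as follows. Draw
$a_k$ from $\pi_k$, and an independent uniform $U_{k+1}$. Advance $X^h$ by
$H_{k+1}=H_h(t_k,X^h,a_k,U_{k+1})$. Let $\tilde H_{k+1}$ be this increment
centered with respect to $U_{k+1}$. Given $a_k$ and the past, apply
Lemma \ref{covch} to turn $\tilde H_{k+1}$ into a vector $\eta_{k+1}$ with
covariance $h\sigma_k\sigma_k^\top(a_k)$. Averaging over $a_k$, we see that
$\eta_{k+1}$ has covariance $S_k$. Its $p$-th moment is at most $Ch^{p/2}$.

Proposition \ref{P} now provides a coupling satisfying \eqref{shadow}. In it,
$(a_k,U_k)$ is a discrete control for the filtration $\Fc_k\vee\sigma(a_k)$.
Define
\begin{align*}
u_{j+1}&=H_{j+1}-\tilde H_{j+1}-h\mu_j(a_j),\\
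v_{j+1}&=\tilde H_{j+1}-\eta_{j+1}
+h\Big(\mu_j(a_j)-\int\mu_j\,d\pi_j\Big).
\end{align*}
The $v_j$ are $(\Fc_j)$-martingale differences. Assumptions \ref{A1} and
\ref{A2}, Lemma \ref{covch} and \eqref{mat} give
\[
\E|u_{j+1}|^2\le Ch^2(e_j^2+h),\qquad\E|v_{j+1}|^2\le Ch(e_j^2+h^{1/2}).
\]
By \eqref{shadow} and \eqref{lead}, the remainder
$R_k=X^h_{t_k}-X_{t_k}-\sum_{j\le k}(u_j+v_j)$ satisfies
$\|R\|_*\le C\hb^{\,r}$. Lemma \ref{gron} yields $\|X^h-X\|_*\le C\hb^{\,r}$.

\paragraph{Step 2: from a discrete control to a weak control.}
Fix a discrete control. Let $b_k$ and $S_k$ be the mean and covariance of
$H_h(t_k,X^h,a_k,U)$ with respect to $U$, and let
$\xi_{k+1}=X^h_{t_{k+1}}-X^h_{t_k}-b_k$. The leader is
$\zeta_k=(X^h_{t_k},a_k,\xi_k)$.

The follower draws the increments of a Brownian motion $B$ on $[t_k,t_{k+1}]$.
It then uses Lemma \ref{covch} to turn
\[
\eta'_{k+1}=\sigma(t_k,X^h,a_k)(B_{t_{k+1}}-B_{t_k})
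\]
into a vector $\eta_{k+1}$ with covariance $S_k$. By \eqref{mat},
$\E|\eta_{k+1}-\eta'_{k+1}|^2\le Ch^{3/2}$.

In the coupling of Proposition \ref{P}, the increments of $B$ after $t_k$ are
independent of $\Fc_k$. So $B$ is a Brownian motion for the filtration equal to
$\Fc_k\vee\sigma(B_s,s\le t)$ at time $t\in[t_k,t_{k+1})$. Let $\alpha=a_k$ on
$(t_k,t_{k+1}]$, and let $X$ be the strong solution of \eqref{sde}. This is a
weak control. Lemma \ref{gron} applies with $\beta=\hb^{\,r}$,
$R_k=\sum_{j\le k}(\xi_j-\eta_j)$ and
\begin{align*}
u_{j+1}&=b_j-\int_{t_j}^{t_{j+1}}\mu(s,X,a_j)\,ds,\\
v_{j+1}&=\eta_{j+1}-\eta'_{j+1}
+\int_{t_j}^{t_{j+1}}\big(\sigma(t_j,X^h,a_j)-\sigma(s,X,a_j)\big)\,dB_s ,
\end{align*}
because $u$ and $v$ obey the same bounds as in Step 1. Thus
$\|X^h-X\|_*\le C\hb^{\,r}$. \qed

\subsection{Proof of Theorem \ref{T1}(ii) and Corollary \ref{Cor}}

\paragraph{Step 1: from a discrete control to a weak control.}
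Given a discrete control, interpolate the increments $\sqrt h\,\Gamma(U_k)$ by
independent Brownian bridges to obtain $B$. Define $\alpha$ and $X$ as in Step 2
of the previous proof. Now $\xi=\eta=\eta'$, so Lemma \ref{gron} applies with
$\beta=\sqrt h$. It gives $\|X^h-X\|_*\le C\hb^{1/2}$.

\paragraph{Step 2: rounding a weak control.}
Conversely, fix a weak control, with filtration $(\Fc_t)$. Write
$(\mu_s,\sigma_s)=(\mu,\sigma)(s,X,\alpha_s)$,
$\Sigma_s=\sigma_s\sigma_s^\top$ and $M=\int\sigma_s\,dB_s$. There is a
deterministic step function $\phi$ with $(s-h)^+\le\phi(s)\le s$ and
\begin{equation}\label{phi}
\E\int_0^T|(\mu_s,\sigma_s)-(\mu_{\phi(s)},\sigma_{\phi(s)})|^2ds\le h .
\end{equation}
Indeed, let $\phi(s)$ be the last point before $s$ of a shifted fine grid, or
$0$ if that point is negative. Then average over the shift, and use the
continuity of translations in $L^2$.

Let $\mathbb T$ be the finite set consisting of $0$ and the values of $\phi$.
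Let $\nu_k$ be the image under $\phi$ of the uniform law on $(t_{k-1},t_k]$. For
$s\le t_k$, put
\[
f_k(s)=\big(1,\ \mu_s,\ \Sigma_s,\ t_k-s,\ |M_{t_k}-M_s|^2\big)\in\R^{n_0},
\qquad n_0=n^2+n+3 .
\]
We construct $\Fc_{t_k}$-measurable measures $\pi_k$ of mass $n_0$ on
$\mathbb T\cap[0,t_k]$, and times $s_k$ in this set, starting from
$\pi_0=n_0\delta_0$. The measure $\pi_k$ represents the control values used by
$\alpha$ and not yet by the scheme.

Given $\pi_{k-1}$, consider the nonnegative measures $\pi'$ on
$\mathbb T\cap[0,t_k]$ with $\int f_k\,d\pi'=\int f_k\,d(\pi_{k-1}+\nu_k)$. They
form a nonempty polytope. Its lexicographically smallest point $\pi'$ is a
measurable choice of vertex, so it has at most $n_0$ atoms. Its mass is $n_0+1$,
so some atom has mass at least $1$. Let $s_k$ be the first such atom, and set
$\pi_k=\pi'-\delta_{s_k}$. Then
\begin{equation}\label{bal}
f_k(s_k)+\int f_k\,d\pi_k=\int f_k\,d\pi_{k-1}+\int f_k\,d\nu_k .
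\end{equation}

Summing the components $\mu$ and $\Sigma$ of \eqref{bal}, we get
\begin{equation}\label{disc}
h\sum_{j\le k}(\mu_{s_j},\Sigma_{s_j})
-\int_0^{t_k}(\mu_{\phi(s)},\Sigma_{\phi(s)})\,ds
=h\int(\mu_s,\Sigma_s)\,(\pi_0-\pi_k)(ds)=O(h).
\end{equation}
The last two components of $f_k$ are nonnegative, and their integrals against
$\nu_k$ are $O(h)$. Their integrals against $\pi_{k-1}$ increase by $O(h)$ when
$f_{k-1}$ is replaced by $f_k$. These statements hold pathwise for $t_k-s$. They
hold in expectation for $|M_{t_k}-M_s|^2$, because $\pi_{k-1}$ is
$\Fc_{t_{k-1}}$-measurable and $M$ is a martingale. Summing \eqref{bal}
therefore gives
\begin{equation}\label{age}
\sum_k(t_k-s_k)\le C\quad\text{a.s.},\qquad
\sum_k\E|M_{t_k}-M_{s_k}|^2\le C .
\end{equation}

Let $\beta_k^2=\E|(\mu,\sigma)(t_{k-1},X,\alpha_{s_k})-(\mu_{s_k},\sigma_{s_k})|^2$.
In case (M), $\beta_k^2\le C\,\E[h+t_k-s_k+|M_{t_k}-M_{s_k}|^2]$. In case (P),
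$\beta_k^2\le C\,\E[(1+\Xi)(h+t_k-s_k)]$. By \eqref{Xi} and \eqref{age}, in both
cases
\begin{equation}\label{beta}
h\sum_k\beta_k^2\le C\hb .
\end{equation}

\paragraph{Step 3: a Gaussian discrepancy.}
Put
\[
\xi_k=\int_{t_{k-1}}^{t_k}\sigma_{\phi(s)}dB_s,\qquad
Q_k=\int_{t_{k-1}}^{t_k}\Sigma_{\phi(s)}ds,\qquad
\zeta_k=(X_{t_k\wedge\cdot},\xi_k,Q_k,s_k,\alpha_{s_k}),
\]
and
\[
P_k=(n_0+1)K^2h\,I+\sum_{j\le k}(h\Sigma_{s_j}-Q_j).
\]
The matrix $P_k$ is a function of $\zeta_{\le k}$, and \eqref{disc} gives
$Q_{k+1}\le K^2hI\le P_k\le ChI$. For $\theta\in\R^n$, the complex exponential
martingale is bounded, so
\[
\E\big[\exp(i\theta\cdot\xi_k+\tfrac12\theta^\top Q_k\theta)\,\big|\,
\Fc_{t_{k-1}}\big]=1 .
\]
It follows that, given $\zeta_{<k}$, the vector
\[
Z_k=\xi_k+(P_{k-1}-Q_k)^{1/2}G
\]
has law $\Nc(0,P_{k-1})$. Let $\mathsf R_k(\zeta_{<k},z;\cdot)$ be a regular
conditional law of $\zeta_k$ given $\zeta_{<k}$ and $Z_k=z$.

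On a new space, draw $D_0$ from $\Nc(0,P_0)$. For $k=1,\dots,N$, draw $\zeta_k$
from $\mathsf R_k(\zeta_{<k},D_{k-1};\cdot)$, then draw an independent uniform
$U_k$, and set
\[
\eta_k=\sqrt h\,\sigma_{s_k}\Gamma(U_k),\qquad D_k=D_{k-1}-\xi_k+\eta_k .
\]
We claim that $\zeta_{\le k}$ has its original law, and that $D_k$ has law
$\Nc(0,P_k)$ given $\zeta_{\le k}$. Suppose that this holds at $k-1$. Then
$(\zeta_{\le k},D_{k-1})$ has the law of the original $(\zeta_{\le k},Z_k)$.
Hence $D_{k-1}-\xi_k$ has law $\Nc(0,P_{k-1}-Q_k)$ given $\zeta_{\le k}$. Adding
$\eta_k$ increases the covariance by $h\Sigma_{s_k}$, which proves the claim.
Since $P_k\le ChI$, we deduce that
\begin{equation}\label{gauss}
\Big\|\Big(\sum_{j\le k}(\eta_j-\xi_j)\Big)_k\Big\|_*
=\|(D_k-D_0)_k\|_*\le C\hb^{1/2}.
\end{equation}

Set $a_{k-1}=\alpha_{s_k}$. This is a discrete control for the filtration equal
to $\sigma(D_0,\zeta_{\le k},U_{<k})$ at step $k-1$. Let $X^h$ be its Euler
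state, and put
\[
u_j=h\big(\mu(t_{j-1},X^h,a_{j-1})-\mu_{s_j}\big),\qquad
v_j=\sqrt h\,\big(\sigma(t_{j-1},X^h,a_{j-1})-\sigma_{s_j}\big)\Gamma(U_j).
\]
By \eqref{phi} and \eqref{disc},
$\E\max_k|X_{t_k}-x_0-\sum_{j\le k}(h\mu_{s_j}+\xi_j)|^2\le Ch$. Together with
\eqref{beta} and \eqref{gauss}, this verifies the hypotheses of
Lemma \ref{gron} with $\beta=\hb^{1/2}$. Theorem \ref{T1}(ii) follows.

\paragraph{Step 4: proof of the corollary.}
Apply Steps 2 and 3, then Step 1, and glue the two couplings. This proves the
first statement. For the second, sample each value $a_k$ of the resulting
control from its conditional law given $(B_{t_k\wedge\cdot},a_{<k})$. This
writes $a_k$ as a function of $B_{t_k\wedge\cdot}$ and of a random variable
independent of $B$, without changing the joint law. Some value of that variable
gives a cost no larger than the average. \qed

\subsection{Proof of Theorem \ref{T2}}

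We use the following duality result \cite[Proposition 5.1]{PTZ}, written with
our sign convention. Consider a convex set of laws under which $\Phi$ and $\Psi$
are integrable and $|\E\Phi|\le C_0$. Suppose that all levels in $z+\B_\eps$ are
feasible. Then the primal and dual values at $z$ are equal. The dual maximizers
form the nonempty set $-\partial V(z)$, and they satisfy
$\|\lambda\|_1\le2C_0/\eps$.

The moments $\E\|X\|^2$ are uniformly bounded over $\Pc$ and $\Pc_h$, so such a
constant $C_0$ exists independently of $h$. By Theorem \ref{T1} and
Assumption \ref{A3}(i), each law in one of the two sets can be matched with a
law in the other so that the expectations of $\Phi$ and of each $\Psi_i$ differ
by at most $\delta_h=C\hb^{\,r}$. In particular,
\[
|d_h(\lambda)-d(\lambda)|\le(1+\|\lambda\|_1)\,\delta_h .
\]

Let $\mathcal Z_h$ be the convex set of levels feasible for the discrete
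problem. We have $\B_{\eps_0}\subset\mathcal Z_h+\B_{\delta_h}$. Comparing
support functions shows that $\mathcal Z_h$ contains the interior of
$\B_{\eps_0-\delta_h}$. So it contains $\B_{3\eps_0/4}$ when $h$ is small. For
$z\in\B_{\eps_0/2}$, the duality result then applies to both problems with
$\eps=\eps_0/4$. This gives (i), with
$|V_h(z)-V(z)|\le(1+8C_0/\eps_0)\delta_h$.

For (ii), we have $-\lambda_h\in\partial V_h(z)$. Hence, for
$z+y\in\B_{\eps_0/2}$,
\[
-\lambda_h\cdot y\le V_h(z+y)-V_h(z)\le V(z+y)-V(z)+C\delta_h .
\]
The $\lambda_h$ are bounded, and this inequality shows that every limit point
lies in $-\partial V(z)=\Lambda(z)$. By Alexandrov's theorem, for almost every
$z$ the convex function $V$ has a gradient $-\lambda^*$ at $z$, and
$V(z+y)-V(z)\le-\lambda^*\cdot y+C_z|y|^2$ for small $y$. Choosing $y$ of length
$\sqrt{\delta_h}$ in the direction of $\lambda^*-\lambda_h$ gives
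$|\lambda_h-\lambda^*|\le(C_z+C)\sqrt{\delta_h}$. \qed

\end{document}
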